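\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[text={6in,9in},centering]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Tw}{\mathrm{Mod}_R^{\mathrm{tw}}}
\newcommand{\act}{\mathrm a}
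\newcommand{\pas}{\mathrm p}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Base}{Base}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Open-Closed String Topology via Rooted Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold, or a Poincar\'e duality space, oriented over a commutative ring spectrum $R$. For any family of branes in $M$ we construct an open-closed topological conformal field theory with values in $R$-modules. The branes may be oriented submanifolds or arbitrary compact local systems. This proves a conjecture stated by Blumberg, Cohen and Teleman, and it lifts Ram\'irez's open-closed \textsc{tqft} from single surfaces to their moduli spaces. We determine the branes for which the positive boundary condition can be dropped. For compact Lie groups and products of odd spheres we show that the theory has nonzero operations in every genus.
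\end{abstract}

\section{Introduction}

String topology studies the operations that cobordisms induce on the homology of the free loop space $LM$ of a closed oriented manifold $M$. The first of them was the loop product of M.~Chas and D.~Sullivan \cite{CS}. In general a cobordism $\Sigma$ gives restriction maps
\[
\Map(\partial_-\Sigma,M)\xleftarrow{\ i\ }\Map(\Sigma,M)\xrightarrow{\ j\ }\Map(\partial_+\Sigma,M),
\]
and one looks for an umkehr map $i^!$ in order to form $j_*i^!$. R.~Cohen and J.~Jones \cite{CJ} obtained $i^!$ for the pair of pants from a Pontrjagin-Thom collapse. R.~Cohen and V.~Godin \cite{CG} treated every $\Sigma$ with an outgoing circle in each component. Godin \cite{God} then let $\Sigma$ vary, and defined operations indexed by the twisted homology of moduli spaces. Recently A.~Bianchi \cite{Bia} constructed a theory of this kind at the level of spectra.

\subsection{Open-closed string topology in families}

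Sullivan \cite{Sul} added open strings, whose ends lie on given submanifolds $L_b\subseteq M$, $b\in\B$, called branes. Write $PM(L_a,L_b)$ for the space of paths from $L_a$ to $L_b$. A.~Ram\'irez \cite{Ram} proved that $h_*LM$ and the $h_*PM(L_a,L_b)$ form a positive-boundary open-closed \textsc{tqft}, provided that $h_*(\ast)$ is a graded field and all the manifolds are $h_*$-oriented. This gives one operation for each diffeomorphism type of cobordism.

Two refinements were expected. Godin conjectured that the homology of the moduli spaces of such cobordisms acts \cite[\S1.2]{God}, and A.~Kupers' thesis \cite{Kup} gives a construction of this homological theory. A.~Blumberg, R.~Cohen and C.~Teleman \cite{BCT} state the stronger conjecture that the operations exist coherently on chains, and so form an open-closed topological conformal field theory in the sense of K.~Costello \cite{Cos}.

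We prove the latter conjecture over every commutative ($E_\infty$) ring spectrum $R$, and for a larger class of branes. For us a brane is any compact local system $E_b$ of $R$-modules on $M$, with a formal dimension $l_b$. It is \emph{proper} if its stalks are perfect $R$-modules. For $\B_0\subseteq\B$, let $\Cob_{\B,\B_0}$ be the $\infty$-category of open-closed cobordisms in which every component has either outgoing boundary or free boundary labeled in $\B_0$. We write $R[K]=R\wedge K_+$.

\begin{maintheorem}\label{thm:A}
Let $M$ be a connected $R$-oriented Poincar\'e duality space of dimension $d$. Let $\{E_b\}_{b\in\B}$ be any family of branes, and let $\B_0\subseteq\B$ consist of proper ones. There is a twisted field theory $Z$ on $\Cob_{\B,\B_0}$ with
\[
Z(S^1)\simeq R[LM],\qquad Z(I_{a,b})\simeq\Sigma^{l_a}\Hom(E_a,E_b).
\]
If $M$ is a closed smooth manifold and the branes are closed $R$-oriented submanifolds, then $Z(I_{a,b})\simeq R[PM(L_a,L_b)]$, and each positive-boundary cobordism acts on homology by Ram\'irez's operation, up to sign.
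\end{maintheorem}

Twisted field theories are defined in Section~\ref{sec:cob}. The twist records degree shifts and signs. Over an ordinary ring it is the determinant line of Proposition~\ref{prop:det}. The case $\B_0=\emptyset$ is the positive-boundary theory, and our condition on $\B_0$ cannot be weakened.

\begin{maintheorem}\label{thm:B}
Suppose that one of the branes is a point of $M$, and let $\B_0\subseteq\B$ be arbitrary. A twisted field theory on $\Cob_{\B,\B_0}$ with the above state spaces exists if and only if every brane in $\B_0$ is proper. If $R$ is a field and $d>0$, no such theory extends over the disk $S^1\to\emptyset$.
\end{maintheorem}

H.~Tamanoi showed that the closed string operation of a single surface of positive genus vanishes, as do the operations of stable homology classes \cite{Tam1,Tam2}. So one may ask whether positive genus contributes anything. It does.

\begin{maintheorem}\label{thm:C}
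Let $R=\Q$. Let $M$ be a compact connected Lie group of rank $r\geq1$, or a product of $r\geq1$ odd-dimensional spheres. For each $g\geq0$, the moduli space of genus $g$ cobordisms from $n=r(2g+r+1)$ circles to one circle has a homology class of degree $2gr+r(r+1)/2$ whose operation $H_*(LM)^{\otimes n}\to H_*(LM)$ is nonzero.
\end{maintheorem}

We know of no earlier example of a nonzero positive-genus operation on the loop homology of a manifold of positive dimension that comes from the uncompactified moduli space. For higher operations on classifying spaces, see \cite{Lah}.

\medskip
Our main tool is a graph with a \emph{rooted forest}. The forest lists the edges that are about to be collapsed, and the roots tell which vertex each of them will cancel. Five $R$-modules for each type of edge then carry all the required homotopies, and the operations become strictly natural and strictly compatible with gluing.

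The closest earlier results are these. Bianchi's open-closed theory \cite{Bia} has the single brane $M$, and the work of Barkan, Steinebrunner and Zhang \cite{BSZ} also has one brane. In characteristic zero, Kontsevich, Takeda and Vlassopoulos \cite{KTV1,KTV2} construct chain-level open-closed operations for smooth Calabi-Yau categories, for surfaces with at least one input and one output. A theory based on local systems is predicted in \cite[\S4.2]{Lur}.

We also borrow several ideas. Graph cobordisms come from \cite{HL,Bia}. The passage to finite sets of base points, and the use of Guirardel and Levitt's outer space \cite{GL}, follow \cite{Bia}. Umkehr maps are characterized by duality as in \cite{CK}, and rooted forests are related to Igusa's framed graphs \cite{Igu}.

The construction uses only homotopy types and fundamental classes, so the same theory serves for all oriented homotopy equivalent brane systems. We do not prove that it is independent of the auxiliary choices in Section~\ref{sec:umkehr}; all our results hold for every choice. We do not compare our higher operations with those of \cite{God,Kup,Bia}. Coefficients without an $E_\infty$ multiplication, which \cite{Ram} allows, are not treated.

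\section{Open-closed cobordisms and twisted field theories}\label{sec:cob}

We use the $\B$-labeled one-manifolds and open-closed cobordisms of \cite[\S2]{Ram}. The interval $I_{a,b}$ has a negative endpoint labeled $a$ and a positive endpoint labeled $b$. A cobordism $\Sigma$ has incoming and outgoing boundary $\partial_\mp\Sigma$, and free boundary $F=\bigsqcup_bF_b$. These form a symmetric monoidal Segal space whose morphism spaces are the moduli spaces $\bigsqcup_\Sigma B\mathrm{Diff}(\Sigma\text{ rel }\partial_\pm\Sigma)$, where diffeomorphisms preserve orientations and labels. (See \cite{BSZ} for the construction without labels.) It contains $\Cob_{\B,\B_0}$.

We call the labels in $\B_0$ \emph{passive} and the others \emph{active}, and write $F=F^\act\sqcup F^\pas$ accordingly.

\begin{definition}\label{def:tw}
Let $\Tw$ be the symmetric monoidal Segal space in which an $n$-simplex consists of $R$-modules $V_0,\dots,V_n$, invertible $R$-modules $\ell_1,\dots,\ell_n$, and maps $\ell_i\otimes V_{i-1}\to V_i$. Composition tensors the $\ell_i$ together. A \emph{twisted field theory} is a map of symmetric monoidal Segal spaces $Z:\Cob_{\B,\B_0}\to\Tw$.
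\end{definition}

Thus each moduli space $\mathfrak M$ of cobordisms from $C_-$ to $C_+$ carries an invertible local system $\ell$, and there are maps
\[
\Big(\colim_{\mathfrak M}\ell\Big)\otimes Z(C_-)\to Z(C_+),
\]
coherently compatible with gluing and disjoint union. Over a field the first factor is the twisted chain complex of $\mathfrak M$, as in \cite{Cos}.

\section{Branes}

For a local system $E$ of $R$-modules on a space $K$, let $C_*(K;E)$ and $C^*(K;E)$ be its colimit and limit. For a map $f$, let $f_!$ be the left adjoint of $f^*$.

\begin{definition}
A \emph{brane} of dimension $l$ on $M$ consists of local systems $E^+=E$ and $E^-$ and a class $c\in\pi_lC_*(M;E^-\otimes E^+)$, such that the maps
\begin{equation}\label{eq:dual}
\Sigma^l\Hom(E^\pm,E')\to C_*(M;E^\mp\otimes E')
\end{equation}
induced by $c$ are equivalences for every local system $E'$. We call $M$ an \emph{$R$-oriented Poincar\'e duality space} of dimension $d$ if it has a given class $[M]\in\pi_dR[M]$ for which $(R,R,[M])$ is a brane.
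\end{definition}

\begin{example}
A compact local system on a connected $M$ is a perfect module over $R[\Omega M]$. With the $l$-fold suspension of its dual module, it is a brane of dimension $l$.

Let $L$ be an $R$-oriented Poincar\'e duality space, and let $f:L\to M$ be any map. Take $E^\pm=f_!R$, and let $c$ be the image of $[L]$ in $R[L\times^h_ML]$. Then \eqref{eq:dual} is Poincar\'e duality for $L$ with coefficients $f^*E'$. For two such branes, $C_*(M;E_a^-\otimes E_b^+)\simeq R[PM(L_a,L_b)]$. The brane is proper when the homotopy fiber of $f$ has perfect $R$-chains, for instance when $L=M$.
\end{example}

\begin{lemma}\label{lem:proper}
For a proper brane, the Poincar\'e dual $c'\in\pi_{l-d}C^*(M;E^-\otimes E^+)$ of $c$ identifies the stalkwise dual $(E^+)^\vee$ with $\Sigma^{d-l}E^-$.
\end{lemma}
\begin{proof}
We have $\Hom(E^+,E')\simeq C^*(M;(E^+)^\vee\otimes E')\simeq\Sigma^{-d}C_*(M;(E^+)^\vee\otimes E')$. Under this identification \eqref{eq:dual} is induced by $c':(E^+)^\vee\to\Sigma^{d-l}E^-$. Taking $E'$ to be the brane of a point shows that $c'$ is an equivalence on stalks.
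\end{proof}

\section{Graphs}

\subsection{Graph cobordisms}

A \emph{set of marks} is a finite set in which every element has a sign and a label in $\B$.

\begin{definition}\label{def:gr}
A \emph{graph cobordism} is a diagram in the $\infty$-category of spaces
\[
\begin{CD}
S_-@>>>F@<<<S_+\\
@VVV @VVV @VVV\\
X_-@>>>W@<<<X_+
\end{CD}
\]
where $S_\pm$ are sets of marks and $X_\pm$ are equivalent to finite graphs, such that:
\begin{enumerate}
\item the top row is equivalent to a compact one-dimensional cobordism, and $F$ is given a fundamental class and a locally constant labeling that induce the signs and labels of $S_\pm$;
\item $W$ can be obtained from $X'=X_-\cup_{S_-^\act}F^\act$ by attaching finitely many cells of dimension at most one;
\item every component of $W$ meets $X_+$ or $F^\pas$.
\end{enumerate}
\end{definition}

Graph cobordisms compose by pushout and form a symmetric monoidal Segal space $\Gr$. A connected surface is one-dimensional, up to homotopy, relative to any proper compact submanifold of its boundary. So passing to homotopy types gives a map $\Cob_{\B,\B_0}\to\Gr$.

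\subsection{Models}

A \emph{pattern} is a groupoid that is free on some finite graph, together with a set of marks, each placed at an object. A \emph{map} of patterns is a functor with a compatible bijection of marks. In a \emph{boundary pattern}, distinct marks have distinct places. A \emph{free extension} $x\subseteq y$ adjoins freely a specified finite set of objects and arrows, called its vertices and edges. The marks of $x$ and $y$ need not be related.

\begin{definition}
A \emph{bare model} consists of:
\begin{enumerate}
\item boundary patterns $x_\pm$ with sets of marks $S_\pm$;
\item a finite graph $f$ whose components are labeled directed cycles and labeled directed paths, a single vertex being allowed as a path;
\item a label-preserving identification of the initial ends of the paths with the positive marks of $S_-$ and the negative marks of $S_+$, and of the final ends with the remaining marks, such that $S_-\to V(f)$ is injective;
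\item a free extension $x_-\subseteq w$, a functor $x_+\to w$, and a functor to $w$ from the free groupoid on $f$, all agreeing on $S_\pm$.
\end{enumerate}
We require that the active edges of $f$, and its active vertices outside $S_-$, go injectively to edges and vertices of the extension. The other vertices and edges of the extension are called \emph{bulk}. Bulk edges are specified only up to inversion. We also require condition~3 of Definition~\ref{def:gr}, so that the classifying spaces form a graph cobordism.
\end{definition}

Take the graph formed by the objects of $w$ and the bulk edges, and identify all non-bulk objects with a base vertex. The wedge of this graph with $f/S_-$ is the \emph{cell graph} $K$. Each cell of $K$ other than the base vertex has a \emph{type}, which is either bulk or a label.

A \emph{morphism} of bare models consists of compatible maps of $x_\pm$, $f$ and $w$. The maps of $x_\pm$ are maps of patterns and equivalences of groupoids. The map of $f$ collapses some edges and preserves directions and labels. Bulk edges go to bulk edges or to identities. We require that the induced map $\phi:K\to K'$ be, up to isomorphism, the collapse of a forest.

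\begin{definition}
A \emph{model} $\Gamma$ is a bare model with a forest $T\subseteq K$ containing all vertices, and with a \emph{root} in each component of $T$. A root is a vertex or an edge, and the base vertex must be a root. The edges of $T$ are called \emph{short} and the others \emph{long}. We require that short passive edges go to identities in $w$.

A \emph{morphism} of models is a morphism of bare models with $\phi^{-1}T'\subseteq T$ that satisfies the following condition. The preimage of a component of $T'$ is a subtree of a component of $T$. Take the cell of this subtree nearest to the root, and call its image the \emph{induced root}. The root of the component of $T'$ must be the induced root or one of its endpoints.
\end{definition}

The cells of $K$ other than the base vertex are partitioned into \emph{blocks}:
\begin{itemize}
\item[$P$:] a root vertex;
\item[$Q$:] a long edge;
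\item[$C$:] a short edge that is not a root, with its endpoint farther from the root;
\item[$D$:] a root edge with both its endpoints.
\end{itemize}
For an edge $u\to v$, a block of the third kind is called $C^-$ if it contains $u$ and $C^+$ if it contains $v$. Up to isomorphism, every morphism is a composite of a pushout along $x_-\to x_-'$, a change of $x_+$, and the following \emph{moves}: split a $D$ into a $C$ and a $P$; \emph{release} a $C$ into a $P$ and a $Q$; \emph{collapse} a $C$.

\section{Mapping spaces and umkehr maps}\label{sec:umkehr}

We work with the $R$-modules of \cite{EKMM}. They form a closed symmetric monoidal topological model category with functorial factorizations, in which every object is fibrant. Call a module \emph{semicofibrant} if its smash product with a cofibrant replacement of $R$ is cofibrant. This class contains the cofibrant modules and $R[K]$ for CW complexes $K$, and is closed under $\wedge$. Smash products of semicofibrant modules, and function modules $F(V,-)$ out of them, have their derived homotopy types.

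\subsection{A strict calculus of operations}

Choose a CW group $G$ with $BG\simeq M$ and a free contractible $G$-CW complex $EG$. Represent each $E_b^\pm$ by a cell $R[G]$-module. For a pattern $x$, let $E(x)$ be the smash product of the modules named by its marks, and put
\[
\Phi(x)=EG^{\ob x}\times\Hom(x,G),\qquad Z(x)=\big(\Phi(x)_+\wedge E(x)\big)/G^{\ob x}.
\]
Here $G^{\ob x}$ acts on functors by conjugation, and on a mark through the factor at its place. Since $x$ is free, $\Phi(x)/G^{\ob x}\simeq\Map(Bx,M)$ naturally. So $Z(x)$ is a semicofibrant model for the chains on $\Map(Bx,M)$ with coefficients given by the marks. It is contravariant in $x$ and takes $\sqcup$ to $\wedge$.

If $x\subseteq y$ is a free extension with vertex set $V$, then $\Phi(y)=\Phi(x)\times N$, where $N=EG^V\times G^{\{\text{edges}\}}$. Define
\[
\Op(x,y)=F\big(\Phi(x)_+\wedge E(x),\ (N_+\wedge E(y))/G^V\big)^{G^{\ob x}}.
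\]
An element reads the coordinates of $x$, consumes the marks of $x$, and writes the new coordinates and the marks of $y$. The actions on the powers of $EG$ are free, so $\Op(x,y)$ computes $\Hom(E(x),\rho_!E(y))$ for the restriction $\rho:\Map(By,M)\to\Map(Bx,M)$. We use four constructions.

\begin{itemize}
\item \emph{Composition} $\Op(y,z)\wedge\Op(x,y)\to\Op(x,z)$ passes the coordinates of $y$ to the second operation by diagonal maps. As $Z(x)=\Op(\emptyset,x)$, it gives an action $\Op(x,y)\wedge Z(x)\to Z(y)$.
\item \emph{Base change} $\Op(x,y)\to\Op(x',x'\cup_xy)$ is defined for a functor $x\to x'$ with a compatible injection of marks. It precomposes with $\Phi(x')\to\Phi(x)$ and leaves the other marks alone.
\item \emph{Restriction} $\Op(x,y')\to\Op(x,y)$ is induced by a map of patterns $y\to y'$ under $x$.
\item \emph{Transport} moves a mark along an arrow $\gamma$, by acting with the image of $\gamma$ in $G$.
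\end{itemize}

These involve only diagonals, projections and group actions, so the following rules hold strictly. Composition is associative and commutes with base change. For a map of patterns $x\to x'$, restricting to $x$ and then acting by an operation is the same as acting by its base change and then restricting; this includes transport. Finally, two operations that are base changed to the same pattern, and consume disjoint sets of marks, commute.

\subsection{The data attached to an edge}

Write $[u\,v]$ for the free groupoid on an edge $u\to v$, and indicate marks by superscripts. For an active label, put
\begin{gather*}
\sP=\Op(\emptyset,v^{-+}),\qquad \sQ=\Op(u^+\sqcup v^-,[u\,v]),\qquad \sD=\Op(\emptyset,[u^-v^+]),\\
\sC^-=\Op(v^-,[u^-v]),\qquad \sC^+=\Op(u^+,[u\,v^+]).
\end{gather*}
For the bulk type, use the same formulas without marks. For a passive label, keep the marks but replace every groupoid, including the empty one, by the trivial one-object groupoid. In each case composition, and restriction along the collapse of $[u\,v]$, give maps
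\[
\sP\wedge\sQ\to\sC^-\leftarrow R,\qquad \sQ\wedge\sP\to\sC^+\leftarrow R,\qquad \sC^-\wedge\sP\to\sD\leftarrow\sP\wedge\sC^+.
\]
The two resulting maps $\sP\wedge\sQ\wedge\sP\to\sD$ agree, and so do the two maps $\sP\to\sD$. We call five modules with such maps an \emph{edge system}. The bulk system has a reflection $u\leftrightarrow v$, which fixes $\sP$ and exchanges $\sC^\pm$.

\begin{lemma}\label{lem:edge}
For each type there is an edge system $(P,Q,C^\pm,D)$ of semicofibrant invertible modules, whose structure maps are weak equivalences, with a map of edge systems to $(\sP,\sQ,\sC^\pm,\sD)$. The map $P\to\sP$ represents $c_b$, $[M]$ or $c_b'$ in the active, bulk and passive cases respectively. In the bulk case everything is equivariant for the reflection, which fixes $P$.
\end{lemma}

\begin{proof}
Let $P$ be a cofibrant sphere module with a map to $\sP$ representing the given class. We claim that the adjoint maps
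\[
\sC^\pm\to F(P,\sD),\qquad \sQ\to F(P,\sC^-)
\]
are weak equivalences. In the active case,
\[
\sD\simeq C_*(M;E^-\otimes E^+),\quad \sC^\pm\simeq\Hom(E^\pm,E^\pm),\quad \sQ\simeq\Hom(E^+\boxtimes E^-,\Delta_!R),
\]
where $\Delta$ is the diagonal of $M$. The first map is \eqref{eq:dual} for $E'=E^\pm$. The second comes from \eqref{eq:dual} in the first variable with $E'=\Delta_!R$. The bulk case is the case $E^\pm=R$. In the passive case $\sD\simeq C^*(M;E^-\otimes E^+)$ and $\sQ\simeq\Hom(E^+\otimes E^-,R)$, and the claim follows from Lemma~\ref{lem:proper}.

Factor $P\to\sP\to\sD$ as an acyclic cofibration $P\to D$ followed by a fibration. Form the pullbacks
\[
\hat Q=\sQ\times_{F(P\wedge P,\sD)}F(P\wedge P,D),\qquad \hat C^\pm=\sC^\pm\times_{F(P,\sD)}F(P,D).
\]
By the claim and right properness, their projections to the second factors are weak equivalences. Let $Q\to\hat Q$ be a cofibrant replacement. As $P$ is invertible, $P\wedge Q\wedge P\to D$ is a weak equivalence. This map and $P\to D$ determine a map $R\vee(P\wedge Q)\to\hat C^-$. Factor it as a cofibration to $C^-$ followed by an acyclic fibration, and define $C^+$ likewise.

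The relations hold by construction. The maps $C^\pm\wedge P\to D$ are weak equivalences, and hence so are the other structure maps. Using functorial factorizations gives the equivariance.
\end{proof}

\section{Definition of the operations}

Fix the data of Lemma~\ref{lem:edge}. For a model $\Gamma$, let $\ell(\Gamma)$ be the smash product, over its blocks, of the modules $P,Q,C^\pm,D$ of the appropriate types. By the reflection symmetry this needs no choice of directions on bulk edges. The structure maps give a weak equivalence $\ell(\Gamma')\to\ell(\Gamma)$ for each move $\Gamma\to\Gamma'$. Moves in different blocks affect different factors. The two ways to release a $D$ block agree, and so do the two ways to collapse it, by the two relations of an edge system. Hence $\ell$ is a contravariant functor on models.

Start from the pattern $x_-$ and apply the operations of the blocks one at a time, each by base change. A long passive edge $u\to v$ acts by first transporting $u^+$ along its image in $w$ and then applying $Q$. A block may be applied as soon as the objects, arrows and marks that it uses are present.

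One admissible order takes the active blocks, then the bulk blocks, then the passive blocks; within each group it works outward from the roots and ends with the long edges. Any two admissible orders differ by exchanges of adjacent independent blocks, and these commute. In the end the groupoid is $w$. Each new vertex $v$ of $f$ has contributed $v^-$ and $v^+$, and each edge $u\to v$ has removed $u^+$ and $v^-$, so the remaining marks are $S_+$.

\begin{definition}
The \emph{operation} of $\Gamma$ is the resulting composite
\[
\mu_\Gamma:\ell(\Gamma)\wedge Z(x_-)\to Z(w)\to Z(x_+).
\]
\end{definition}

\begin{proposition}\label{prop:nat}
The maps $\mu_\Gamma$ form a strict natural transformation of contravariant functors of $\Gamma$.
\end{proposition}
\begin{proof}
A change of $x_+$ affects only the last restriction. For a pushout along $x_-\to x_-'$, apply the base change rule to each block. For a splitting or a release, apply the two new blocks consecutively and use that Lemma~\ref{lem:edge} provides a map of edge systems.

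Consider the collapse of a block $C$. On $R\to C$ its operation is restriction along the functor that collapses the edge, or the identity in the passive case. The base change rule moves this restriction past all the later blocks. This gives the operation of the collapsed model followed by $Z(w')\to Z(w)$, as required.
\end{proof}

\begin{remark}\label{rem:discrete}
Suppose that $f$ is empty, and let $A=\ob x_-$. Then $x_-\subseteq w$ and its operation are base changes from the discrete groupoid $A$. So the composite of $\mu_\Gamma$ with $Z(x_+)\to Z(\emptyset)=R$ factors through a map $\ell(\Gamma)\wedge R[M^A]\to R$. This map is natural in $\Gamma$ by the same proof, which never used that $x_-\to x_-'$ is an equivalence.
\end{remark}

\section{Gluing}

Let $\Gamma_1$ be a model from $x_0$ to $x_1$, and $\Gamma_2$ a model from $x_1$ to $x_2$. Define $\Gamma_1\#\Gamma_2$ by $w=w_1\cup_{x_1}w_2$ and $f=f_1\cup_{S_1}f_2$. These are homotopy pushouts, because $w_2$ is a free extension of $x_1$ and $S_1$ embeds in $f_2$.

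The cell graph contains $K_1$ with quotient $K_2$, so the short edges of the two models together form a forest. Each of its components either contains exactly one component of $T_1$, or is a non-base component of $T_2$. We keep the corresponding root. The blocks of $\Gamma_1\#\Gamma_2$ are then those of $\Gamma_1$ and those of $\Gamma_2$.

Gluing is functorial in morphisms of models. Up to the canonical isomorphisms of pushouts it is associative and commutes with disjoint union, and the models without blocks and with $x_-=w=x_+$ are units.

\begin{proposition}\label{prop:glue}
Under the canonical isomorphism $\ell(\Gamma_1\#\Gamma_2)\cong\ell(\Gamma_2)\wedge\ell(\Gamma_1)$ we have $\mu_{\Gamma_1\#\Gamma_2}=\mu_{\Gamma_2}\circ(1\wedge\mu_{\Gamma_1})$. Also $\mu_{\Gamma\sqcup\Gamma'}=\mu_\Gamma\wedge\mu_{\Gamma'}$.
\end{proposition}
\begin{proof}
Apply the blocks of $\Gamma_1$ first. Those of $\Gamma_2$ then act by base change along $x_1\to w_1$, and the base change rule gives the formula. The second statement is immediate.
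\end{proof}

\section{The string topology field theory}

Let $\cP_n$ be the category of strings of $n$ composable models. Thus $\cP_0$ consists of boundary patterns and their equivalences. Gluing makes $\cP_\bullet$ a simplicial symmetric monoidal category, up to coherent isomorphism, with a map to $\Gr_\bullet$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:models}
The map $|\cP_n|\to\Gr_n$ is an equivalence for every $n\geq0$.
\end{lemma}

Let $\mathcal N_n$ be the ordinary category of strings as in Definition~\ref{def:tw} that are made of semicofibrant modules, with weak equivalences as morphisms. Localization is symmetric monoidal on semicofibrant modules, so it gives a map $|\mathcal N_\bullet|\to\Tw$. Propositions~\ref{prop:nat} and~\ref{prop:glue} give a simplicial symmetric monoidal functor $\cP_\bullet^{\mathrm{op}}\to\mathcal N_\bullet$. We define $Z$ as the composite
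\begin{equation}\label{eq:Z}
\Cob_{\B,\B_0}\to\Gr\simeq|\cP_\bullet^{\mathrm{op}}|\to|\mathcal N_\bullet|\to\Tw.
\end{equation}

For each type let $p\in\pi_mP$ be the given generator, where $m$ is $l_b$, $d$ or $l_b-d$ in the active, bulk and passive cases. Define $q\in\pi_{-m}Q$ by $pq=1$ in $\pi_0C^-$.

\begin{proposition}\label{prop:det}
If $R$ is an ordinary ring, the twist of \eqref{eq:Z} is the graded line
\[
\det H_*(\Sigma,\partial_-\Sigma)^{\otimes d}\otimes\bigotimes_b\det H_*(F_b,F_b\cap\partial_-\Sigma)^{\otimes(l_b-d)},
\]
compatibly with gluing. Each determinant lies in the degree given by the Euler characteristic.
\end{proposition}
\begin{proof}
We have $pqp=p$ in $\pi_*D$, and hence $qp=1$ in $\pi_0C^+$. In the bulk case the reflection fixes $p\in\pi_*D$ and reverses the three factors of $pqp$, so it multiplies $q$ by $(-1)^d$.

Releasing all short edges writes $\pi_*\ell(\Gamma)$ as a product of one $p$ for each vertex and one $q$ for each edge. For each type this product is the $m$th power of the determinant of the reduced cellular chains of that part of $K$. By the relations $pq=1=qp$, collapsing an edge induces the usual isomorphism of determinants. Gluing juxtaposes the generators, which gives the usual isomorphism for a subcomplex and its quotient. Finally, the bulk and active cells together compute $H_*(\Sigma,\partial_-\Sigma)$.
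\end{proof}

\begin{proposition}\label{prop:compare}
Suppose that $M$ is a closed smooth manifold and the branes are closed $R$-oriented submanifolds. On a positive-boundary cobordism $\Sigma$, with $\ell$ trivialized by the classes $p$ and $q$, the theory \eqref{eq:Z} induces the operation of \cite[\S8]{Ram} up to sign.
\end{proposition}
\begin{proof}
Choose a graph in $\Sigma$ that contains $\partial_-\Sigma\cup F$ and is a deformation retract. It is a well-partitioned open-closed fat graph in the sense of \cite{Ram}. Build it from $\partial_-\Sigma$ one cell at a time. Pontrjagin-Thom maps are compatible with composition and pullback \cite[\S6]{Ram}. So Ram\'irez's umkehr map is a composite of maps pulled back from $N\to\ast$, for a vertex, and from the diagonal $N\to N\times N$, for an edge. Here $N=L_b$ for a cell of $F_b$, and $N=M$ otherwise.

These maps are fiberwise. Pushing them forward along $N\to M$ gives elements of $\pi_*\sP$ and $\pi_*\sQ$ in the active or bulk system. The first is $p$. Their product is $\pm1$, since the diagonal followed by a projection is the identity. Multiplication by $p$ is injective on $\pi_*\sQ$, so the second element is $\pm q$. If all labels are active, the composite is therefore $\pm\mu_\Gamma$ for the model on this graph with no short edges.

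For a passive label, regard the cells of $F_b$ as bulk cells and let $f$ run along them. A bulk vertex followed by $c_b'$ gives $c_b$. The bulk and passive operations of an edge compose to an element of the active $\pi_*\sQ$. Its product with $c_b$ is $\pm1$, by the relations $pq=1$ for those two types. So the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take \eqref{eq:Z}. By the description of $Z(x)$, its state spaces are $R[LM]$ and $C_*(M;E_a^-\otimes E_b^+)\simeq\Sigma^{l_a}\Hom(E_a,E_b)$. The rest is Proposition~\ref{prop:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Existence is Theorem~\ref{thm:A}. Conversely, let $\ast$ be the point brane and let $b\in\B_0$. Both strips $\emptyset\to I_{\ast,b}\sqcup I_{b,\ast}$ and $I_{b,\ast}\sqcup I_{\ast,b}\to\emptyset$ lie in $\Cob_{\B,\B_0}$, and they satisfy the zigzag identities. The twists are invertible, so $Z(I_{\ast,b})$ is dualizable and hence perfect. This module is the stalk of $E_b$.

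If the disk $S^1\to\emptyset$ is adjoined, every cobordism is generated, so $R[\Omega M]$ is perfect. Over a field, $\pi_1M$ is then finite and $H_*(\Omega M)$ has a top degree $t\geq0$. The $\pi_1M$-module $H_t(\Omega M)$ is induced from the trivial group, so it has nonzero invariants. These give a nonzero class of degree $t$ in $C^*(M;R[\Omega M])\simeq\Sigma^{-d}R$. This is impossible when $d>0$.
\end{proof}

\section{Operations of positive genus}

Let $R=\Q$ and let $M$ be as in Theorem~\ref{thm:C}. Then $H^*(M)$ is an exterior algebra on classes $z_1,\dots,z_r$ of odd degrees $d_\alpha$, and $\sum d_\alpha=d$. For a chain complex $V$ put
\[
\cA(V)=\mathrm{Sym}\Big(\bigoplus_\alpha\Sigma^{-d_\alpha}V\Big),
\]
and give the $\alpha$th summand \emph{weight} $d_\alpha$. The $z_\alpha$ define a natural map $\cA(C_*X)\to C^*(\Map(X,M))$. It is an equivalence when $X$ is a finite set. It is injective on cohomology when $X$ is a finite union of circles. Indeed $M$ is nilpotent and rationally a product of the $K(\Q,d_\alpha)$, and the degree zero generators of $\cA(C_*X)$ are winding numbers, which range over a lattice.

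\subsection{A formula for the operations}

Consider a family, over a space $Y$, of connected cobordisms without free boundary from a fixed nonempty union of circles $X$ to one circle. Let $\cH=H_1(\Sigma,X)$, a local system of rank $k=-\chi(\Sigma)$. Let $\partial:\cH\to C_*X$ be the connecting map, in the derived category of local systems on $Y$. The operation of the family, followed by $\Q[LM]\to\Q$, is a map
\[
\tau:\ell\to C^*(\Map(X,M)).
\]
The exterior algebra $\cA(\cH)$ has top weight $kd$. Since $r\equiv d\pmod2$, Proposition~\ref{prop:det} identifies its top weight part with $\ell$.

\begin{proposition}\label{prop:formula}
The map $\tau$ lifts to $\cA(C_*X)$ so that its component of weight $kd$ is a nonzero multiple of $\cA(\partial)|_\ell$.
\end{proposition}
\begin{proof}
Let $\mathcal Y=Y\times_{\Gr_1}\cP_1$. By Lemma~\ref{lem:models}, $|\mathcal Y|\simeq Y$, so maps of local systems may be computed on $\mathcal Y$. There Remark~\ref{rem:discrete} factors $\tau$ through $C^*(M^A)\simeq\cA(\Q[A])$, which gives the lift. By excision, $\partial$ factors through the boundary map $\partial_A:\cH\to\Q[A]$ of the bulk graph relative to $A$.

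It is enough to compare two natural maps from $\ell$ to the weight $kd$ part of $\cA(\Q[A])$. Both functors are concentrated in degree $-kd$, so such a map is determined by its effect on homology. Collapsing a maximal tree of $K$ does not change $A$. So we need only consider models without bulk vertices, for which the edges are a basis of $\cH$.

For these the operation is the product, over the edges, of the image of $q$ in $H^d(M\times M)$. The relation $pq=1$ says that this image is the diagonal class, up to sign. That class is annihilated by each $z_\alpha\otimes1-1\otimes z_\alpha$, so it is a nonzero multiple of their product. The product over the $k$ edges is thus a fixed nonzero multiple of $\cA(\partial_A)$.
\end{proof}

Write $\epsilon_j\in H^0(Y;\cH^\vee)$ and $\xi_j\in H^1(Y;\cH^\vee)$ for the components of $\partial$ at $H_0$ and $H_1$ of the $j$th circle. Let $z_{\alpha j}$ and $\bar z_{\alpha j}$ be the corresponding generators of $\cA(C_*X)$. Up to a nonzero factor, the component in Proposition~\ref{prop:formula} is
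\begin{equation}\label{eq:formula}
\prod_\alpha\Big(\sum_j\epsilon_jz_{\alpha j}+\xi_j\bar z_{\alpha j}\Big)^k,
\end{equation}
where each power is taken with coefficients in the exterior algebra of $\cH^\vee$.

\subsection{A family on which the formula is nonzero}

For $1\leq\alpha\leq r$ take disjoint index sets $J_\alpha=\{a_{\alpha\beta}:\alpha\leq\beta\leq r\}$ and $U_\alpha$, where $U_\alpha$ has $k_\alpha=2g+|J_\alpha|$ elements. Their union $I$ has $n$ elements. Put $s=\sum|J_\alpha|=r(r+1)/2$.

Let $S$ be a smooth projective complex curve of genus $g$ with one point removed, and let $Y\subset S^I$ be the space of configurations of distinct points $y_j$. Trivialize the tangent bundle of $S$ and remove small disks around the $y_j$. This gives a family of cobordisms from $n$ circles to one. Glue a fixed pair of pants to the output. We regard its free input as a disk removed around a fixed point $y_0$ of an enlarged surface $S'\supset S$. For this family $k=2g+n$.

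The common kernel of the $\epsilon_j$ for $j\in I\setminus J_\alpha$ is
\[
\cH_\alpha=H_1\big(S',\{y_j:j\in\{0\}\cup J_\alpha\}\big).
\]
It has rank $k_\alpha$ and unipotent monodromy. Hence the coefficient in \eqref{eq:formula} of the monomial $\prod_\alpha\big(\prod_{j\in I\setminus J_\alpha}z_{\alpha j}\prod_{j\in U_\alpha}\bar z_{\alpha j}\big)$ is a nonzero multiple of $\tau_1\cdots\tau_r$, where
\[
\tau_\alpha=\prod_{j\in U_\alpha}\xi_j|_{\cH_\alpha}\in H^{k_\alpha}(Y;\Lambda^{k_\alpha}\cH_\alpha^\vee)\cong H^{k_\alpha}(Y).
\]
For $j\in U_\alpha$, the class $\xi_j|_{\cH_\alpha}$ is that of the extension
\begin{equation}\label{eq:ext}
0\to\Q\to H_1\big(S'\setminus y_j,\{y_i:i\in\{0\}\cup J_\alpha\}\big)\to\cH_\alpha\to0,
\end{equation}
whose kernel is spanned by a loop around $y_j$. It is defined integrally.

\begin{lemma}\label{lem:conf}
The class $\tau_1\cdots\tau_r\in H^{2gr+s}(Y)$ is nonzero.
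\end{lemma}
\begin{proof}
\emph{Step 1: a linear functional.} We use the Leray spectral sequence of $Y\subset S^I$. By \cite{Tot}, its $E_2$ term is generated over $H^*(S^I)$ by classes $\omega_{ij}=\omega_{ji}$ of bidegree $(0,1)$. The relations are $\omega_{ij}^2=0$, the Arnold relations, and $\gamma^{(i)}\omega_{ij}=\gamma^{(j)}\omega_{ij}$ for $\gamma\in H^1(S)$. The differential $d_2\omega_{ij}$ is the diagonal class, which lies in $H^1(S)\otimes H^1(S)$ because $H^2(S)=0$. As $H^1(S)$ is pure of Hodge weight one, $E_2^{i,j}$ is pure of weight $i+2j$. Differentials preserve weights, so $E_3=E_\infty$, as in \cite{Tot}.

Give the elements of $U_\alpha$ the color $\alpha$, and give $a_{\alpha\beta}$ the color $\beta$. Let $\Lambda$ be the exterior algebra on $r$ copies of $H^1(S)$ and on $s$ generators $v_{\alpha\beta}=v_{\beta\alpha}$. Call a monomial in the $\gamma^{(i)}$ and $\omega_{ij}$ \emph{simple} if each index in $I$ occurs exactly once. Define $\psi:E_2\to\Lambda$ to be zero on monomials that are not simple. On a simple monomial, replace $\gamma^{(i)}$ by $\gamma$ in the copy given by the color of $i$, and replace $\omega_{ij}$ by the generator $v$ indexed by the two colors.

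Each relation, including $\gamma^{(i)}\gamma'^{(i)}=0$, involves only monomials with a repeated index. So $\psi$ is well defined. Since $d_2$ preserves the multiplicities of the indices, $\psi d_2=\delta\psi$, where the derivation $\delta$ takes $v_{\alpha\beta}$ to the diagonal class in the copies $\alpha$ and $\beta$. But $\psi$ vanishes on $E_2^{*,s+1}$, as there are only $s$ generators $v$. Thus $\psi$ descends to $E_\infty^{2gr,s}$. It gives a functional, valued in the top exterior power $\Lambda^{2gr+s}\cong\Q$, on the classes of filtration at least $2gr$ in $H^{2gr+s}(Y)$. (For $r=1$, compare the complex of \cite{BC}.)

\smallskip
\emph{Step 2: leading terms.} Replacing relative cohomology by that of a mapping cone extends the integral lattice of $\cH_\alpha^\vee$ to a local system on $S^{J_\alpha}$. It is an extension of $H^1(S;\Z)$ by $\Z^{J_\alpha}$. Tensoring with $\mathbb R/\Z$ gives a bundle $\mathbb T$ of $k_\alpha$-tori over $S^{J_\alpha}$. The space $\mathbb T$ is also a principal torus bundle over $S^{J_\alpha}\times\mathrm{Jac}$, where $\mathrm{Jac}=H^1(S;\mathbb R/\Z)$. Let $t_a$, $a\in J_\alpha$, generate the cohomology of its fiber.

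Let $\iota\in H^1(\mathbb T;\cH_\alpha^\vee)$ be the tautological class. Then $\iota^{k_\alpha}/k_\alpha!$ restricts to a generator on each $k_\alpha$-torus. In the spectral sequence of the principal bundle it has filtration at least $2g$, with leading term $\beta\prod_at_a$. Here $\beta$ is a top class of $\mathrm{Jac}$ plus terms having a factor $\gamma^{(a)}$ with $a\in J_\alpha$.

For integers $\lambda_j$, the class $\sum_{j\in U_\alpha}\lambda_j\xi_j$ is the pullback of $\iota$ along a map $Y\to\mathbb T$ over $S^{J_\alpha}$. We read off two facts from \eqref{eq:ext}.

First, moving $y_j$ around a loop changes a cycle by its intersection number with that loop. So the map $Y\to\mathrm{Jac}$ is homotopic to the restriction of the sum of Abel-Jacobi maps on $S^I$, with multiplicities $\lambda_j$. By homotopy lifting we obtain a map from the pair $Y\to S^I$ to the principal bundle, and hence a map of spectral sequences.

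Second, on a small loop of $y_j$ around $y_a$ the class $\xi_j$ takes the value $\epsilon_a$, up to a uniform sign, and it extends across all the other diagonals. So $t_a$ pulls back to $\pm\sum_j\lambda_j\omega_{aj}$.

It follows that $(\sum_{j\in U_\alpha}\lambda_j\xi_j)^{k_\alpha}/k_\alpha!$ has filtration at least $2g$. Its leading term is
\[
\pm\prod_{i=1}^{2g}\Big(\sum_{j\in U_\alpha}\lambda_j\gamma_i^{(j)}\Big)\prod_{a\in J_\alpha}\Big(\sum_{j\in U_\alpha}\lambda_j\omega_{aj}\Big)
\]
plus monomials in which some $a\in J_\alpha$ is repeated. Here $\gamma_1,\dots,\gamma_{2g}$ is a basis of $H^1(S;\Z)$.

\smallskip
\emph{Step 3: evaluation.} Multiply these classes over $\alpha$. A simple monomial in the product is obtained by distributing the elements of each $U_\alpha$ bijectively among its $k_\alpha$ factors. All such monomials have the same image under $\psi$. This image is nonzero, since each $v_{\alpha\beta}$ occurs exactly once. Therefore
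\[
\psi\Big(\prod_\alpha\frac1{k_\alpha!}\Big(\sum_{j\in U_\alpha}\lambda_j\xi_j\Big)^{k_\alpha}\Big)=\pm\prod_\alpha k_\alpha!\,\prod_j\lambda_j,
\]
with a sign independent of the $\lambda_j$. Both sides are polynomials in the $\lambda_j$. Comparing the coefficients of $\prod_j\lambda_j$ gives $\psi(\tau_1\cdots\tau_r)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:formula} and Lemma~\ref{lem:conf}, the lift of $\tau$ has a nonzero coefficient in $H^{2gr+s}(Y)$. Since $\cA(H_*X)$ injects into $H^*(\Map(X,M))$, some class in $H_{2gr+s}(Y)$ has a nonzero operation. That operation factors through the operation of the same class before the pair of pants was glued on. So the latter is nonzero too.
\end{proof}

\appendix
\section{The homotopy type of the category of models}

This appendix proves Lemma~\ref{lem:models}. A category is called contractible if its classifying space is, and all colimits are homotopy colimits. We use two standard facts. The classifying space of the total category of a cartesian or cocartesian fibration is the colimit of those of its fibers. A groupoid with an equivalence to a given $1$-type $X$ is the same as a set $A$ of objects with a $\pi_0$-surjective map $A\to X$, and a functor over a given map of $1$-types is the same as a lift on objects.

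\subsection{Base points and subdivisions}

Given $S\to X$, let $\Base(X)$ be the category of boundary patterns identified with it. Its objects are finite sets $A\supseteq S$ with a $\pi_0$-surjective map to $X$ under $S$. Let $\Sub(F)$ be the category of graphs $f$ as in a bare model, identified with $F$ relative to $S_\pm$, and their collapses.

\begin{lemma}\label{lem:sub}
For every $k\geq0$, the maps
\[
\colim_{\Base(X)}A^k\to X^k,\qquad \colim_{\Sub(F)}V(f)^k\to F^k
\]
are equivalences.
\end{lemma}
\begin{proof}
The homotopy fibers are the categories of objects with lifts of $k$ given points. For $\Base(X)$, fix an object $A_0$ and write $\underline k=\{1,\dots,k\}$. The natural zigzag
\[
A\leftarrow A\sqcup\underline k\to(A\cup_SA_0)\sqcup\underline k\leftarrow A_0\sqcup\underline k
\]
contracts this category.

For $\Sub(F)$ we may assume that $F$ is connected. If $F$ is an interval with at most one incoming end, the one-vertex graph is terminal. If both ends are incoming, a subdivision is determined by its nonempty ordered set of edges. The colimit is then the fat realization of $(\Delta^1)^k$, which is contractible.

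If $F$ is a circle, the fiber is the category $\cS$ of $\Z$-periodic directed lines with $k$ chosen vertices. Let $\cS'$ consist of such lines with a nonempty set $\sigma$ of edges lying within one period. Its morphisms are the collapses for which $\sigma'\subseteq\sigma$. Collapsing the edges outside the translates of $\sigma$ deforms $|\cS'|$ to the fat realization of the $k$th power of the simplicial real line. So $\cS'$ is contractible.

The functor $\cS'\to\cS$ is a cartesian fibration. Over a line with $m$ edges per period, its fiber realizes to the complex of subsets of $\Z$ of diameter less than $m$. This is contractible for $m\geq2$. Hence the inclusion of the full subcategory $m\geq2$ in $\cS$ is nullhomotopic. The functor that bisects every edge factors through this subcategory, and collapsing the second halves is a natural map from it to the identity. So $\cS$ is contractible.
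\end{proof}

\subsection{Trees}

Fix a finite set $B$. Let $\mathcal G$ be the category of finite based graphs $\Theta$ with a map from $B$ to the vertices, with forest collapses as morphisms. Let $h(\Theta)$ be the set of half-edges and elements of $B$ at the base vertex. A map $h(\Theta)\to X'$ tells how to replace the base vertex by $X'$, and so produces a space under $X'\sqcup B$. The assignment $\Theta\mapsto(X')^{h(\Theta)}$ is a covariant functor.

The next lemma is a form of \cite[Theorem B]{Bia}. We derive it from the following theorem of Guirardel and Levitt \cite{GL}. Let $\pi'=G_1*\dots*G_p*F_m$ be a Grushko decomposition of a finitely generated group, with $p\geq1$ and $p+m\geq2$. Consider the minimal simplicial $\pi'$-trees with trivial edge stabilizers whose nontrivial vertex stabilizers are the conjugates of the $G_i$. The space of such metric trees up to scale is contractible in the weak topology. Equivalently, their poset under collapse is contractible, where redundant bivalent vertices are ignored.

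\begin{lemma}\label{lem:trees}
Let $X'$ be equivalent to a finite graph, and let $W$ be obtained from it by attaching finitely many cells of dimension at most one. Let $B\to W$ be such that $X'\sqcup B$ meets every component. Then the map from $\colim_{\mathcal G}(X')^{h(\Theta)}$ to the $\infty$-groupoid of spaces under $X'\sqcup B$ has contractible fiber over $W$.
\end{lemma}
\begin{proof}
We may assume that $W$ is connected, with fundamental group $\pi$. In its universal cover, the preimage of $X'$ has contractible components. They form a $\pi$-set $N$. Let $\tilde B$ be the preimage of $B$. Passing to universal covers identifies the fiber with the classifying space of the following nonempty category $\cT(\pi,N,\tilde B)$. An object is a cocompact $\pi$-tree $U$ without inversions and with trivial edge stabilizers. It has an equivariant injection $N\to V(U)$, off whose image the action is free, and an equivariant map $\tilde B\to V(U)$. Morphisms are equivariant collapses respecting these maps.

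Form $U^+$ by attaching a leaf for each element of $\tilde B$, so that $N'=N\sqcup\tilde B$ embeds in its vertices. Write $N'=\bigsqcup_j\pi/H_j$, a nonempty set. Put $G_j=H_j\times\Z/3$, and let $\pi'$ be the amalgam of $\pi$ with the $G_j$ along the $H_j$. It is the free product of conjugates of the $G_j$ and a free group. This is a Grushko decomposition, since each $G_j$ has central torsion. Put $N''=\bigsqcup_j\pi'/G_j$ and $\cT'=\cT(\pi',N'',\emptyset)$.

The category $\cT'$ is contractible. Indeed, collapsing onto the convex hull of $N''$ deforms it to the subcategory of minimal trees. If $N''$ is a point, that subcategory is trivial. Otherwise, forgetting redundant vertices is a cocartesian fibration to the poset of \cite{GL}. Its fibers are products of copies of $\Delta_{\mathrm{inj}}^{\mathrm{op}}$, one for each orbit of edges, and so are contractible.

Define $i:\cT(\pi,N,\tilde B)\to\cT'$ by
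\[
i(U)=(\pi'\times_\pi U^+)\cup_{\pi'\times_\pi N'}N''.
\]
This is a tree, because its Borel construction is $B\pi'$. Conversely, for $U'\in\cT'$ let $\rho(U')$ be the convex hull of $N'\subseteq N''$. It is cocompact because $\pi$ is finitely generated.

We check that $\pi$ acts freely on $\rho(U')$ off $N'$. Suppose that $1\neq\gamma\in\pi$ fixes a point of $N''$, and choose any object $U_0$. That point is the only fixed point of $\gamma$ in $i(U_0)$. It therefore lies in the invariant subtree $U_0^+$, and so in $N'$.

Thus $\rho$ is a functor to $\cT(\pi,N,\tilde B)$. The natural collapses $U\leftarrow U^+\to\rho\,i(U)$ make this category a homotopy retract of $\cT'$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:models}}

Fix a point of $\Gr_n$. We must show that the category of strings of models identified with it is contractible. For $n=0$ this is Lemma~\ref{lem:sub} with $k=0$.

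For $n>0$, forgetting the first model is a cartesian fibration, with pullback given by precomposing $x_+\to w$. By induction it is enough to treat its fibers. So we fix one graph cobordism and the pattern $x_+$, and consider the category of its models. We remove the data in three steps.

\smallskip
\emph{Step 1: the passive boundary.} Remember only $f^\pas$ with its rooted forest. Since short passive edges go to identities, any morphism of these data lifts without changing $w$. So this functor is a cocartesian fibration. By the argument of Step~2, its base has the homotopy type of $\Sub(F^\pas)$, which is contractible. We may therefore fix the passive data.

Let $\bar f$ be $f^\pas$ with its short edges collapsed, and put
\[
B=(\ob x_+\setminus S_+)\sqcup(V(\bar f)\setminus S_-).
\]
The functors from $x_+$ and $f^\pas$ to $w$ now amount to a lift of $B\to W$ to $\ob w$. By condition~3 of Definition~\ref{def:gr}, $X'\sqcup B$ meets every component of $W$.

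\smallskip
\emph{Step 2: roots and forests.} Forgetting the roots is a cocartesian fibration, with pushforward given by the induced roots. A fiber realizes to the product of the non-base components of $T$. This is contractible; it is here that we need edges to be allowed as roots. Forgetting $T$ is then a cartesian fibration, with pullback $\phi^{-1}T'$. In each fiber the forest without edges is terminal.

\smallskip
\emph{Step 3: the bulk.} What remains is an object of $\mathcal D=\Base(X_-)\times\Sub(F^\act)$, a bulk graph $\Theta\in\mathcal G$, an attaching map
\[
h(\Theta)\to A'=\ob x_-\cup_{S_-^\act}V(f^\act),
\]
and an identification of the resulting space with $W$ under $X'\sqcup B$. The classifying space of these data is the fiber over $W$ of $\colim_{\mathcal G}\colim_{\mathcal D}(A')^{h(\Theta)}$.

The set $A'$ is a homotopy pushout, and products of spaces commute with colimits. So Lemma~\ref{lem:sub} gives $\colim_{\mathcal D}(A')^k\simeq(X')^k$ for all $k$. The fiber is therefore the one in Lemma~\ref{lem:trees}, and it is contractible.\qed

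\end{document}
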